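\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\RP}{\mathrm{RP}}

\title{NP-hardness of Learning Constant-Depth Circuits,\\ Even with Nearly Twice the Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $d\ge 2$, circuits of depth $d$ are properly PAC learnable in polynomial time if and only if $\NP=\RP$. Previously this was known for $d=2$. Hardness persists when the target is a monotone formula of depth $d$ and size $n$, the hypothesis is a circuit of depth $2d-2$ and any polynomial size, and its error only has to be at most $1/2-n^{-\gamma}$ for a fixed $\gamma<1$. We also obtain the corresponding gap for fitting a circuit to a given list of examples.
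\end{abstract}

\section{Introduction}

In Valiant's PAC model \cite{Val}, a learner receives independent examples $(x,F(x))$, where $F$ is an unknown function from a known class and $x$ comes from an arbitrary unknown distribution on $\bits^n$. With probability at least $2/3$ it has to output a hypothesis with small error under that distribution. The learner has \emph{advantage} $\eta$ if this error is at most $1/2-\eta$. It is \emph{proper} if the hypothesis is represented in the same way as the target. Thus a proper learner for circuits of depth $d$ outputs a circuit of depth $d$, whose size is limited only by the running time.

If $\NP=\RP$, such learners exist, since one can then find a small circuit consistent with the examples \cite{BEHW}. For $d=2$ the converse is known. Pitt and Valiant \cite{PV} proved NP-hardness under a tight bound on the number of terms of the hypothesis. Alekhnovich, Braverman, Feldman, Klivans and Pitassi \cite{ABFKP} removed this bound: unless $\NP=\RP$, DNFs cannot be learned by DNFs, or by disjunctions of halfspaces, of any polynomial size. Feldman \cite{Fel} extended the result for DNF hypotheses to learning with membership queries. Khot and Saket \cite{KS} and Ghoshal and Saket \cite{GS} ruled out constant advantage for hypotheses built from a constant number of terms or halfspaces, respectively.

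For $d\ge3$, the known hardness results rest on cryptographic or average-case assumptions. These concern factoring \cite{Kha}, refuting random $k$-SAT \cite{DSS}, local pseudorandom generators \cite{DV}, or learning with errors \cite{Var}. Such results apply to all efficiently computable hypotheses, but there are obstacles to proving anything so general by a reduction from an NP-complete problem \cite{ABX}. Recent work in meta-complexity gives worst-case hardness for neighbouring problems. Ilango \cite{Ila} treats the minimization of constant-depth formulas given by truth tables, under randomized quasi-polynomial reductions. Hirahara \cite{Hir} proves NP-hardness of learning programs with a size gap of $n^{o(1)}$. Cavalar, de Rezende, Gray and Santhanam \cite{CRGS} rule out efficient learning of monotone formulas by monotone circuits under the randomized Exponential Time Hypothesis. To our knowledge, NP-hardness of properly learning depth-$d$ circuits has been open for every $d\ge 3$.

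We prove it for a class of hypotheses much larger than the class of targets. Let $\mathcal H_d$ consist of all circuits of depth at most $2d-2$, together with all circuits of depth $2d-1$ whose output gate is an AND.

\begin{theorem}\label{thm:learn}
Let $d\ge2$ and $0<\gamma<1$. If $\NP\ne\RP$, then no polynomial-time algorithm learns monotone formulas of depth $d$ and size at most $n$ in $n$ variables with advantage $n^{-\gamma}$ using hypotheses from $\mathcal H_d$. Consequently, circuits of depth $d$ are properly PAC learnable in polynomial time if and only if $\NP=\RP$.
\end{theorem}

For example, depth $3$ cannot be learned by depth $4$, nor depth $10$ by depth $18$. The theorem is also new for $d=2$, both in the size of the advantage and in allowing AND--OR--AND hypotheses.

The reduction starts from H{\aa}stad's systems of linear equations modulo $2$ \cite{Has01}. We fill a $p\times p$ board with random equations and ask for the sum of their right-hand sides. Given an assignment that satisfies almost all equations, this sum can usually be recovered from $3p$ bits, one for each row, column and diagonal. If there is no good assignment, we show that every CNF of bounded width has correlation at most $2^{-\Omega(p^2)}$ with the sum. Taking logarithmically many boards, in the manner of the product construction of \cite{ABFKP}, turns the difference between $p$ and $p^2$ into an arbitrary polynomial gap in size.

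A CNF, unlike a term, can impose constraints between different boards. We control these by relativization, a technique of Dantchev and Riis \cite{DR}: the boards occupy a few random positions among many, and the other positions are blank. The analysis uses a covering argument as in \cite{FSS,SBI}. Garl\'{\i}k \cite{Gar} combined these two tools to prove that automating $k$-DNF resolution is NP-hard.

Finally, we compose the construction with itself. The main step is a switching lemma (Theorem \ref{thm:switch}) for random projections, in the sense of Rossman, Servedio and Tan \cite{RST}, that holds only because the input to the reduction is unsatisfiable. Each composition adds one layer to the target in the satisfiable case, and removes two layers from the hypothesis in the unsatisfiable case.

Our second theorem is the corresponding statement for explicit lists of examples. It shows that the least depth of a polynomial-size circuit fitting a list is hard to approximate within any factor below $2$.

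\begin{theorem}\label{thm:list}
Let $d\ge2$, $c\ge1$ and $0<\gamma<1$. It is NP-hard under randomized polynomial-time reductions to distinguish the following two cases, given a list of labelled strings from $\bits^n$.
\begin{enumerate}[(i)]
\item Some monotone formula of depth $d$ and size at most $n$ classifies the whole list correctly.
\item Every circuit in $\mathcal H_d$ of size at most $n^c$ errs on at least a $1/2-n^{-\gamma}$ fraction of the list.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and logarithms are to base $2$. A \emph{circuit} has AND and OR gates of unbounded fan-in and has literals as inputs. Its \emph{size} is the number of nodes, inputs included. The \emph{height} of a node is the largest number of gates on a path ending in it, and the \emph{depth} of the circuit is the height of its output. A formula is \emph{monotone} if it has no negative literals. It is \emph{layered} of depth $d$ if every path from the output to an input passes through exactly $d$ gates, which alternate in type starting with OR. A $t$-\emph{CNF} is a CNF with at most $t$ literals in each clause. Its clauses are taken in some fixed order.

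Let $\Sigma_e(t,S)$ be the class of functions computed by circuits of depth at most $e$ and size at most $S$ with an OR gate at the output, where each input node may now be a decision tree of depth at most $t$. The class is closed under fixing variables and under negating variables. Merging OR gates gives the following observation:
\begin{equation}\label{eq:normal}
\begin{gathered}
\text{every } G\in\Sigma_2(t,S) \text{ is a disjunction of at most $S$ functions } C_\ell,\\
\text{where each $C_\ell$ is a $t$-CNF and } \neg C_\ell\in\Sigma_2(t,S).
\end{gathered}
\end{equation}

For a distribution $\mu$ and a Boolean function $g$, let $\mu(g)=\Pr_{x\sim\mu}[g(x)=1]$.

\begin{definition}
Let $(\mu_0,\mu_1)$ be a pair of distributions on strings of the same length. A function $F$ \emph{separates} the pair with error $\xi$ if $\mu_0(F)\le\xi$ and $\mu_1(\neg F)\le\xi$. For $K\ge1$, the pair is $(K,\beta)$-\emph{hard} for a class of functions if every $g$ in the class satisfies
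\[
\mu_1(g)\le K\bigl(\mu_0(g)+\beta\bigr).
\]
\end{definition}

Our samplers may draw uniform integers from any given range. Simulating this with fair coins introduces an exponentially small statistical error, which does not affect Theorems \ref{thm:learn} and \ref{thm:list}. We use two results of H{\aa}stad.

\begin{theorem}[\cite{Has01}]\label{thm:3lin}
For every $\varepsilon>0$ there is a polynomial-time map from CNFs $\varphi$ to lists of linear equations over $\mathbb F_2$, each in exactly three distinct variables, with the following properties. If $\varphi$ is satisfiable, some assignment satisfies at least a $1-\varepsilon$ fraction of the list. Otherwise, every assignment satisfies at most a $1/2+\varepsilon$ fraction.
\end{theorem}

\begin{theorem}[\cite{Has86}; see {\cite[Section 4.4]{OD}}]\label{thm:hastad}
Let $G$ be a DNF or CNF of width at most $s$. Leave each variable free independently with probability $\rho$, and fix the others uniformly at random. The restricted function has decision tree depth at least $\ell$ with probability at most $(5\rho s)^\ell$.
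\end{theorem}

\section{Boards of Linear Equations}

We write the equation $x_u+x_v+x_w=b$ as the tuple $(u,v,w,b)$. It is convenient to have a form of Theorem \ref{thm:3lin} that treats the three places in an equation separately.

\begin{lemma}\label{lem:system}
For every $\varepsilon>0$ there is a polynomial-time map from CNFs $\varphi$ to lists $\mathcal E$ of $m$ equations $(u,v,w,b)\in[m]^3\times\mathbb F_2$, exactly half of which have $b=0$, such that the following hold.
\begin{enumerate}[(i)]
\item If $\varphi$ is satisfiable, some $\alpha\colon[m]\to\mathbb F_2$ violates at most an $\varepsilon$ fraction of $\mathcal E$.
\item If $\varphi$ is unsatisfiable, then for all $f_1,f_2,f_3\colon[m]\to\bits$,
\[
\Bigl|\E_{(u,v,w,b)\in\mathcal E}\bigl[(-1)^b f_1(u)f_2(v)f_3(w)\bigr]\Bigr|\le9\varepsilon.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take the list from Theorem \ref{thm:3lin} and add a copy on new variables with all right-hand sides complemented. Complementing an assignment shows that the copy has the same optimum. Then write each equation in all six orders. This gives $\mathcal E$ and (i).

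Let $\Lambda(f_1,f_2,f_3)$ be the expectation in (ii). It is a symmetric trilinear form. For $f\colon[m]\to\{-1,1\}$, soundness applied to $f$ and to $-f$ gives $|\Lambda(f,f,f)|\le2\varepsilon$. The variables of an equation are distinct, so independent random rounding extends this bound to $f\colon[m]\to[-1,1]$. For $\sigma\in\{-1,1\}^3$ put $f_\sigma=\sigma_1f_1+\sigma_2f_2+\sigma_3f_3$. Then
\[
48\,\Lambda(f_1,f_2,f_3)=\sum_\sigma\sigma_1\sigma_2\sigma_3\,\Lambda(f_\sigma,f_\sigma,f_\sigma),
\]
and each of the eight summands has absolute value at most $27\cdot2\varepsilon$.
\end{proof}

\begin{definition}
Fix an integer $p\ge1$. A \emph{cell} is a pair $(i,j)\in\mathbb Z_p\times\mathbb Z_p$. There are $3p$ \emph{lines}: the \emph{rows}, on which $i$ is constant, the \emph{columns}, on which $j$ is constant, and the \emph{diagonals}, on which $i+j$ is constant. A \emph{board} assigns a member of $\mathcal E$ to each cell. It is \emph{even} or \emph{odd} according to the sum of its $p^2$ right-hand sides.

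The \emph{view} of a cell is its equation. The view of a row is the sequence of the first variables $u$ of its $p$ equations. Views of columns and diagonals are defined in the same way from the variables $v$ and $w$, respectively.

The \emph{code} of a board has one bit for each line or cell and each possible view of it. This bit is $0$ if the board has that view there, and $1$ otherwise. The \emph{blank} is the all-ones string of the same length.
\end{definition}

Exactly half of the boards are even. Each cell lies on one line of each kind, and two distinct lines share at most one cell. A code has at most $3pm^p+p^2m$ bits.

\section{The Relativized Distributions}\label{sec:dist}

Let $t,k\ge1$ be integer constants. Choose an integer $p$, and then $\varepsilon>0$, so that with $\theta=2^{-8kp-4}$ we have
\begin{equation}\label{eq:constants}
\exp\Bigl(-\frac{p^2}{2t^2}\Bigr)\le\frac\theta8,\qquad
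9\varepsilon\,2^{p^2}\le\frac\theta8,\qquad
6p^2\varepsilon\le2^{-kp}.
\end{equation}
Let $\mathcal E$ be the list given by Lemma \ref{lem:system} for $\varphi$ and $\varepsilon$. Let $L$ be a multiple of $4$ with $2^L\ge m$, sufficiently large in terms of the constants, and put
\[
Q=2^{pL},\qquad S=Q^k.
\]

Our strings consist of $L$ \emph{buckets}, each of which has $Q$ \emph{positions}. A position holds the code of a board or the blank. Since $m^p\le Q$, the total length is at most $Q^3$. An \emph{item} is a pair consisting of a position in $[Q]$ and a board. It is even or odd as its board is. Given items $x=(x_1,\dots,x_L)$ and a set $Y\subseteq[L]$, let $x_Y$ be the string in which $x_j$ is placed in bucket $j$ for each $j\in Y$, and all remaining positions are blank.

\begin{definition}\label{def:pair}
Let $x_1,\dots,x_L$ be independent uniform even items. The distribution $\mu_1$ is that of $x_{[L]}$.

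To sample $\mu_0$, choose in addition a uniform ordering $j_1,\dots,j_L$ of the buckets and a uniform $a\in[L]$. Write $Y_i=\{j_1,\dots,j_i\}$. Output $x_{Y_{a-1}}$ with a uniform odd item placed in bucket $j_a$.
\end{definition}

Both distributions can be sampled in time polynomial in $Q$.

\section{The Upper Bound}

\begin{theorem}\label{thm:upper}
If $\varphi$ is satisfiable, then a monotone DNF of size at most $Q^9$ separates $(\mu_0,\mu_1)$ with error $1/S$.
\end{theorem}

\begin{proof}
Take $\alpha$ from Lemma \ref{lem:system}. The \emph{signature} of a board has one bit for each line and one for each cell. The bit of a line is the sum of $\alpha$ over the $p$ variables in its view. The bit of a cell is $1$ if $\alpha$ violates its equation. Each bit of the signature is determined by a single view. The sum of all these bits equals the sum of the right-hand sides of the board.

Call a sequence $\sigma=(\sigma_1,\dots,\sigma_L)$ of bit strings of this format \emph{admissible} if each $\sigma_j$ has even weight and at most $L$ cell bits are $1$ in total. There are at most $2^{3pL}(3p^2)^L\le Q^5$ admissible sequences. For each of them we form a term. At every position of bucket $j$, the term contains the code bits of all views that would produce a signature bit different from the one in $\sigma_j$. The term is true exactly when, for every $j$, each board present in bucket $j$ has signature $\sigma_j$. Let $F$ be the disjunction of these terms. Its size is at most $1+Q^5(1+Q^3)\le Q^9$.

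Every string drawn from $\mu_0$ contains an odd board, so $\mu_0(F)=0$. A string drawn from $\mu_1$ is accepted unless more than $L$ of its cells are violated. For $L$ independent uniform boards this has probability at most $\binom{p^2L}{L}\varepsilon^L\le(3p^2\varepsilon)^L$. Conditioning all boards to be even multiplies the bound by $2^L$. By \eqref{eq:constants}, $\mu_1(\neg F)\le 2^{-kpL}=1/S$.
\end{proof}

\section{The Lower Bounds}

We first show that, for unsatisfiable $\varphi$, the pair $(\mu_0,\mu_1)$ is hard for $\Sigma_2(t,S)$. We then derive a switching lemma from this kind of hardness. The argument for a single board uses the following estimate.

\begin{lemma}\label{lem:hit}
Let $\mathcal A$ be a family of subsets of a finite set $W$, each of size at most $q$, where $q\ge1$. Put $\lambda=1/(2q)$. Then
\[
\Bigl|\sum_{E}(-\lambda)^{|E|}\Bigr|\le(1-\lambda)^{|W|},
\]
where the sum is over the sets $E\subseteq W$ that meet every member of $\mathcal A$.
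\end{lemma}

\begin{proof}
We use induction on $|W|$. If $\mathcal A$ is empty, equality holds. If $\emptyset\in\mathcal A$, the sum is $0$. Otherwise take $\{w_1,\dots,w_r\}\in\mathcal A$ and group the sets $E$ by the least $i$ with $w_i\in E$. The contribution of the $i$th group is $-\lambda$ times a sum of the same kind over the ground set $W\setminus\{w_1,\dots,w_i\}$. Hence the absolute value of the whole sum is at most
\[
\lambda\sum_{i=1}^r(1-\lambda)^{|W|-i}\le\frac{q\lambda}{(1-\lambda)^q}(1-\lambda)^{|W|}\le(1-\lambda)^{|W|},
\]
since $(1-\lambda)^q\ge1-q\lambda=q\lambda$.
\end{proof}

\begin{lemma}\label{lem:board}
Suppose that $\varphi$ is unsatisfiable, and let $C$ be a $t$-CNF in the bits of one code. The probabilities that $C$ accepts a uniform even board and a uniform odd board differ by at most $\theta/2$.
\end{lemma}

\begin{proof}
Let $\chi$ be $1$ on even boards and $-1$ on odd boards. It suffices to prove $|\E[\chi C]|\le\theta/4$ for a uniform board.

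A clause \emph{exposes} a cell if it contains a bit belonging to that cell, or bits belonging to two different lines through it. A clause exposes at most $t+\binom t2\le t^2$ cells. For a set $E$ of cells, let $C_E$ be the conjunction of the clauses that expose no cell of $E$. In particular $C_\emptyset=C$.

Suppose $E\ne\emptyset$. Choose a cell in $E$ and fix the equations in all other cells. Each clause of $C_E$ now depends on at most one of the three variables $u,v,w$ in the chosen cell. So $C_E$ has the form $f_1(u)f_2(v)f_3(w)$, while $\chi=\pm(-1)^b$. By Lemma \ref{lem:system}, $|\E[\chi C_E]|\le9\varepsilon$.

Put $\lambda=1/(2t^2)$ and $\Phi=\sum_E(-\lambda)^{|E|}C_E$. On any fixed board, $C_E=1$ if and only if $E$ meets the set of exposed cells of each false clause. Lemma \ref{lem:hit} therefore gives $|\Phi|\le(1-\lambda)^{p^2}$ on every board. Since $C=\Phi-\sum_{E\ne\emptyset}(-\lambda)^{|E|}C_E$, we obtain
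\[
|\E[\chi C]|\le(1-\lambda)^{p^2}+9\varepsilon\,2^{p^2}\le\theta/4
\]
from \eqref{eq:constants}.
\end{proof}

The next lemma is the purpose of relativization. A $t$-CNF that accepts a typical positive example still accepts it when boards are erased, provided that a bounded number of them are kept.

\begin{lemma}\label{lem:pin}
Let $r=4k+2$, and let $C$ be a $t$-CNF. With probability at least $1-S^{-2}$ over $x$, the following holds. If $C(x_{[L]})=1$, then there is $P\subseteq[L]$ with $|P|\le rt^2$ such that $C(x_Y)=1$ for all $Y\supseteq P$.
\end{lemma}

\begin{proof}
Call $x$ \emph{exceptional} if there are $Y\subseteq[L]$ and distinct $j_1,\dots,j_r\notin Y$ such that, for each $i\in[r]$, the string $x_{Y\cup\{j_1,\dots,j_{i-1}\}}$ falsifies $C$, and the first false clause reads the position of $x_{j_i}$ in bucket $j_i$. For fixed $Y,j_1,\dots,j_r$, revealing the items in order bounds the probability by $(t/Q)^r$. As $Lt\le Q^{1/2}$, the probability that $x$ is exceptional is at most
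\[
2^LL^r(t/Q)^r\le Q^{1-r/2}=S^{-2}.
\]

Fix a non-exceptional $x$ with $C(x_{[L]})=1$. A clause that is false on $x_Y$ reads the position of some $x_j$ with $j\notin Y$. Repeatedly add such a $j$ for the first false clause. This shows that
\begin{equation}\label{eq:repair}
\text{every $Y$ has a superset $Y'$ with } |Y'\setminus Y|<r \text{ and } C(x_{Y'})=1.
\end{equation}

We build $P$ in $t$ rounds, starting from $\emptyset$. Call a clause \emph{undecided} if it is false on $x_Y$ for some $Y\supseteq P$. Its \emph{support} is the set of $j\notin P$ such that it reads the position of $x_j$ in bucket $j$. The support of an undecided clause is nonempty and has size at most $t$.

In each round, take a maximal family of undecided clauses with pairwise disjoint supports. Some $Y\supseteq P$ falsifies all of them at once, and any superset of $Y$ that satisfies them adds an element of each support. By \eqref{eq:repair}, the family has fewer than $r$ members. Add their supports to $P$. By maximality, each clause that remains undecided loses an element of its support. After $t$ rounds no clause is undecided, and $|P|\le rt^2$.
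\end{proof}

\begin{theorem}\label{thm:lower}
There is a constant $K=K(t,k)$ such that, if $\varphi$ is unsatisfiable, then $(\mu_0,\mu_1)$ is $(K,1/S)$-hard for $\Sigma_2(t,S)$.
\end{theorem}

\begin{proof}
Let $g=\bigvee_\ell C_\ell$ as in \eqref{eq:normal}. Choose $x$ and the ordering as in Definition \ref{def:pair}. For $i\in[L]$, let $s_{\ell,i}$ be the probability that $C_\ell$ accepts $x_{Y_{i-1}}$ with a fresh uniform even item placed in bucket $j_i$. Call step $i$ \emph{thin} for $C_\ell$ if $C_\ell(x_{Y_i})=1$ and $s_{\ell,i}<\theta$.

Given the ordering and the earlier items, a step is thin with probability less than $\theta$. Hence $C_\ell$ has at least $L/4$ thin steps with probability at most $2^L\theta^{L/4}=S^{-2}$. With probability at least $1-1/S$, every $C_\ell$ has fewer thin steps than that.

By Lemma \ref{lem:pin} and a union bound, with probability at least $\mu_1(g)-1/S$ over $x$, some $C_\ell$ accepts $x_{[L]}$ and has a set $P$ as in that lemma. Fix such $\ell$ and $P$ as functions of $x$. Put $\kappa=3^{rt^2}$, with $r$ as in the lemma. Since $L$ is large, $P\subseteq Y_{L/2}$ holds with probability at least $1/\kappa$ over the ordering. Thus, with probability at least
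\[
\bigl(\mu_1(g)-1/S\bigr)/\kappa-1/S,
\]
we have $C_\ell(x_{Y_i})=1$ for all $i>L/2$, and fewer than $L/4$ steps are thin for $C_\ell$. In that case $s_{\ell,a}\ge\theta$ for at least a quarter of the values $a\in[L]$.

For such an $a$, apply Lemma \ref{lem:board} at each position of bucket $j_a$, with the rest of the string fixed, and average over the positions. It follows that $C_\ell$ accepts $x_{Y_{a-1}}$ with a uniform odd item in bucket $j_a$ with probability at least $\theta/2$. Therefore
\[
\mu_0(g)\ge\frac\theta8\Bigl(\frac{\mu_1(g)-1/S}{\kappa}-\frac1S\Bigr),
\]
which gives the theorem with $K=8\kappa/\theta$.
\end{proof}

In the rest of this section, $(\mu_0,\mu_1)$ is an arbitrary pair, and a string in its domain is called a \emph{block}. For a sequence $y$ of blocks, $y[j\leftarrow z]$ is obtained by replacing the $j$th block with $z$. We show that a function for which the pair is hard rarely notices one positive block planted among many negative ones. The proof uses the familiar connection between switching and sensitivity \cite{LMN,Bop}.

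\begin{lemma}\label{lem:plant}
Fix $e,t\ge1$. Let $M$ be sufficiently large, let $R\le M$, and suppose that $(\mu_0,\mu_1)$ is $(K,\beta)$-hard for $\Sigma_e(t,M)$. Let $H\in\Sigma_e(t,M)$ be a function of $R$ blocks. With probability at least $1-M^{-3}$ over $y\sim\mu_0^R$,
\[
H(y)=0\quad\text{implies}\quad
\Pr_{j\in[R],\,z\sim\mu_1}\bigl[H(y[j\leftarrow z])=1\bigr]\le K\Bigl(\frac{(\log M)^{e+2}}{R}+\beta\Bigr).
\]
\end{lemma}

\begin{proof}
Put $s=\lceil5\log M\rceil+1$, $\rho=(10s)^{-e}$ and $\sigma=(s+1)/\rho$. Then $s\ge t$ and $\sigma+1\le(\log M)^{e+2}$.

Consider any $g\in\Sigma_e(t,M)$ in $R$ Boolean variables. Apply $e$ successive restrictions, each leaving a variable free with probability $1/(10s)$. Using Theorem \ref{thm:hastad} once for each gate, we see that $g$ becomes a decision tree of depth at most $s$, except with probability $M2^{-s}\le M^{-4}/2$. The combined restriction can be sampled by choosing a uniform $u\in\bits^R$ and freeing each coordinate with probability $\rho$. If $g$ has at least $\sigma$ sensitive coordinates at $u$, then at least $s+1$ of them are freed with probability at least $1/2$, and the restricted function has decision tree depth greater than $s$. So $g$ has at least $\sigma$ sensitive coordinates at a uniform $u$ with probability at most $M^{-4}$.

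Now draw $y^0,y^1\sim\mu_0^R$ independently and apply this to $g(u)=H(y_1^{u_1},\dots,y_R^{u_R})$. The blocks selected by a uniform $u$ and the blocks not selected form two independent samples $y,y'\sim\mu_0^R$. Hence
\[
X=\bigl|\{j:H(y[j\leftarrow y'_j])\ne H(y)\}\bigr|
\]
satisfies $\Pr[X\ge\sigma]\le M^{-4}$. By Markov's inequality, $\Pr[X\ge\sigma\mid y]\le1/R$ except with probability $M^{-3}$ over $y$. For the remaining $y$ we have $\E[X\mid y]\le\sigma+1$.

Fix such a $y$ with $H(y)=0$, and put $H_j(z)=H(y[j\leftarrow z])$. Then $\sum_j\mu_0(H_j)\le\sigma+1$. Each $H_j$ is in $\Sigma_e(t,M)$, so $\mu_1(H_j)\le K(\mu_0(H_j)+\beta)$. Averaging over $j$ finishes the proof.
\end{proof}

\begin{definition}\label{def:proj}
A \emph{random projection} with $N$ groups of $R$ blocks consists of independent blocks $y_{i,j}\sim\mu_0$ for $i\in[N]$ and $j\in[R]$, and of an independent \emph{secret} $(j_i,z_i)$ for each group $i$. Here $j_i\in[R]$ is uniform and $z_i\sim\mu_1$. For $B\subseteq[N]$, the string $y^B$ is obtained from $y$ by replacing $y_{i,j_i}$ with $z_i$ for all $i\in B$. The \emph{projection} of a function $G$ is $B\mapsto G(y^B)$, viewed as a function of $N$ Boolean variables.
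\end{definition}

\begin{theorem}\label{thm:switch}
For all integers $t,k\ge1$ there is an integer $h=h(t,k)\ge t$ such that the following holds for every $K$ and all sufficiently large $R$. Suppose that $(\mu_0,\mu_1)$ is $(K,1/R)$-hard for $\Sigma_2(t,R^k)$ and that $N\le R^{1/h}$. Then for every $G\in\Sigma_2(t,R^k)$, the projection of $G$ has a decision tree of depth at most $h$ with probability at least $1-R^{-k}$.
\end{theorem}

\begin{proof}
Put $r=2k+2$, $q=t+r$ and $h=4rq$. A subset of $[N]$ is \emph{small} if it has at most $rq$ elements. There are only $O(R^{1/2})$ sequences of at most $2rq$ elements of $[N]$. Here and below the implicit constants depend on $t$ and $k$.

Write $G=\bigvee_\ell C_\ell$ as in \eqref{eq:normal}. The \emph{tests} are $G$ and the functions $\neg C_\ell$. They all belong to $\Sigma_2(t,R^k)$. For $B\subseteq[N]$ define a test $H_B$ as follows. If $G(y^B)=0$, let $H_B=G$. Otherwise let $H_B=\neg C_\ell$ for the least $\ell$ with $C_\ell(y^B)=1$. Thus $H_B$ is determined by $y^B$, and $H_B(y^B)=0$.

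A \emph{jump} is a pair $(B,T)$ of disjoint sets with $1\le|T|\le q$ and $H_B(y^{B\cup T})=1$. A \emph{chain} is a sequence of $r$ jumps $(B_a,T_a)$ in which the $T_a$ are pairwise disjoint and $B_a\subseteq T_1\cup\dots\cup T_{a-1}$. We claim that the following three events hold together with probability at least $1-R^{-k}$.
\begin{enumerate}[(E1)]
\item There are no $\ell$, small $B$ and distinct $i_1,\dots,i_r\notin B$ such that, for each $a\in[r]$, the string $y^{B\cup\{i_1,\dots,i_{a-1}\}}$ falsifies $C_\ell$, and the first false clause reads block $(i_a,j_{i_a})$.
\item For every test $H$, small $B$ and $i\notin B$ with $H(y^B)=0$, we have $H(y^{B\cup\{i\}})=1$ with probability at most $R^{-1/2}$ over a fresh choice of the secret of group $i$.
\item There is no chain.
\end{enumerate}

For fixed $\ell,B,i_1,\dots,i_r$, revealing the secrets in order bounds the probability of the pattern in (E1) by $(t/R)^r$. So (E1) fails with probability $O(R^{k+1/2-r})$.

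For (E2), fix $H,B,i$ and all blocks of $y^B$ outside group $i$. The blocks of group $i$ are still independent samples from $\mu_0$. Lemma \ref{lem:plant} with $M=R^k$ applies, and its bound is below $R^{-1/2}$ for large $R$. A union bound shows that (E2) fails with probability $O(R^{k+1/2-3k})$.

Suppose now that there is a chain. For each $a$, add the elements of $T_a$ to $B_a$ in increasing order. At some point we have a small set $B'_a$ and a next element $i_a\in T_a$ with
\begin{equation}\label{eq:flip}
H_{B_a}(y^{B'_a})=0,\qquad H_{B_a}(y^{B'_a\cup\{i_a\}})=1.
\end{equation}
There are $O(R^{1/2})$ choices for all the $T_a$, $B_a$ and $i_a$. Fix one. Reveal $y$, and then the secrets of $T_1,\dots,T_r$ in turn, each set in increasing order. Just before the secret of $i_a$ is revealed, we know $H_{B_a}$ and $y^{B'_a}$. We therefore also know whether the bound in (E2) holds for the triple $(H_{B_a},B'_a,i_a)$. The conditional probability that this bound holds and \eqref{eq:flip} occurs is at most $R^{-1/2}$. Multiplying over $a$, we find that (E2) holds and (E3) fails with probability $O(R^{1/2-r/2})$. All three estimates are $O(R^{-k-1/2})$, which proves the claim.

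Assume (E1) and (E3). We describe the decision tree. At any stage, let $B$ be the set of queried variables that were answered $1$. If there is a jump $(B,T)$ with all of $T$ unqueried, query $T$ and continue. Otherwise output $G(y^B)$. By (E3) there are fewer than $r$ rounds. So the depth is at most $rq\le h$, and $B$ is always small.

To check correctness, consider a leaf with set $B$ and an input $B^*$ that reaches it. Then $B\subseteq B^*$, and $B^*\setminus B$ is unqueried. Suppose that $G(y^{B^*})\ne G(y^B)$. We find a jump $(B,T)$ with $T\subseteq B^*\setminus B$, which is impossible at a leaf.

If $G(y^B)=1$, then $H_B=\neg C_\ell$ for some $\ell$, and a clause of $C_\ell$ is false on $y^{B^*}$. Let $T$ consist of the groups in $B^*\setminus B$ that this clause reads. The clause is also false on $y^{B\cup T}$, and $1\le|T|\le t$. So $(B,T)$ is a jump.

If $G(y^B)=0$, choose $\ell$ with $C_\ell(y^{B^*})=1$, and start with $T=\emptyset$. While $C_\ell(y^{B\cup T})=0$, the first false clause reads a block $(i,j_i)$ with $i\in B^*\setminus(B\cup T)$; add this $i$ to $T$. By (E1) the process stops with $|T|<r$. Then $G(y^{B\cup T})=1$, so again $(B,T)$ is a jump.
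\end{proof}

\section{Proofs of Theorems \ref{thm:learn} and \ref{thm:list}}

We first combine the upper and lower bounds by induction on the depth. We assume throughout that the length $|\varphi|$ is at least $2$.

\begin{theorem}\label{thm:induct}
For all integers $d\ge2$ and $t,k\ge1$ there are constants $K,c_0$ and an algorithm with the following properties. Given a CNF $\varphi$ and an integer $Z\ge|\varphi|^{c_0}$, it samples either member of a pair $(\mu_0,\mu_1)$ on $\bits^Z$ in time polynomial in $Z$.
\begin{enumerate}[(i)]
\item If $\varphi$ is satisfiable, a layered monotone formula of depth $d$ and size at most $Z$ separates the pair with error $Z^{-k}$.
\item If $\varphi$ is unsatisfiable, the pair is $(K,Z^{-k})$-hard for $\Sigma_{2d-2}(t,Z^k)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By increasing $c_0$ we may assume that $Z$ exceeds any required constant and any required polynomial in $|\varphi|$. Strings shorter than $Z$ are padded with zeros, which preserves (i) and (ii).

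\emph{Base case: $d=2$.} Use Section \ref{sec:dist} with $10k$ in place of $k$. Let $L$ be the largest multiple of $4$ such that $Q^9\le Z$. Then $2^L\ge m$ and $Z\le Q^{10}$, so $S\ge Z^k$. The statement follows from Theorems \ref{thm:upper} and \ref{thm:lower}.

\emph{Induction step: from $d$ to $d+1$.} Given $t,k$, let $h=h(t,8k)$ be the constant from Theorem \ref{thm:switch}, and put
\[
R=\lfloor Z^{1/3}\rfloor,\qquad N=\lfloor R^{1/h}\rfloor.
\]
Then $Z\le R^4$ and $Z\le N^{8h}$. The \emph{inner} pair is given by the base case with parameters $t,8k$ and length $R$. The \emph{outer} pair $(\nu_0,\nu_1)$ is given by the induction hypothesis for depth $d$, with parameters $h,16hk$ and length $N$. Note that $N^{16hk}\ge Z^{2k}$.

To sample $\mu_b$, draw $x\sim\nu_b$ and, independently, a random projection for the inner pair with $N$ groups of $R$ blocks. If $d$ is odd, output $y^B$ with $B=\{i:x_i=1\}$. If $d$ is even, output the bitwise complement of $y^B$ with $B=\{i:x_i=0\}$. The length is $NR^2\le Z$.

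Suppose that $\varphi$ is satisfiable. Let $F^*$ be the disjunction of $R$ copies of the inner DNF, one for each block of a group. It is a monotone DNF of size at most $R^2$. On group $i$ of $y^B$ it tells whether $i\in B$, except with probability $R^{1-8k}$. If $d$ is odd, the bottom gates of the outer formula are ORs, and we substitute $F^*$ for each input. If $d$ is even, they are ANDs, and we substitute the monotone CNF obtained from $F^*$ by exchanging AND and OR. In both cases two adjacent layers merge. The result is a layered monotone formula of depth $d+1$ and size at most $NR^2\le Z$. Its error is at most $Z^{-2k}+NR^{1-8k}\le Z^{-k}$.

Suppose that $\varphi$ is unsatisfiable, and let $g\in\Sigma_{2d}(t,Z^k)$. Negating variables does not change any of our classes, so the two parities of $d$ are treated alike. Each gate of $g$ of height at most $2$ computes a function in $\Sigma_2(t,R^{4k})$ or the negation of one. By Theorem \ref{thm:switch}, all these gates project to decision trees of depth at most $h$, except with probability $R^{4k}R^{-8k}\le Z^{-k}$. The input trees always project to trees of depth at most $t\le h$. So, outside the exceptional event, the projection $g'$ of $g$, as a function of $x$, lies in $\Sigma_{2d-2}(h,Z^k)$. It therefore satisfies
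\[
\nu_1(g')\le K'\bigl(\nu_0(g')+Z^{-2k}\bigr),
\]
where $K'$ is the constant of the outer pair. The projection is independent of $x$. Averaging over it gives
\[
\mu_1(g)\le K'\bigl(\mu_0(g)+Z^{-2k}\bigr)+Z^{-k}\le2K'\bigl(\mu_0(g)+Z^{-k}\bigr).\qedhere
\]
\end{proof}

One more planting step turns this one-sided hardness into a bound on the advantage. Both theorems of the introduction follow from the resulting statement.

\begin{theorem}\label{thm:general}
Let $d\ge2$ and $c\ge1$ be integers, and let $0<\gamma<1$. There is a polynomial-time algorithm that, given a CNF $\varphi$, outputs an integer $n\ge|\varphi|$ in unary and a polynomial-time sampler for a distribution $\mathcal D$ on $\bits^n\times\bits$ with the following properties.
\begin{enumerate}[(i)]
\item If $\varphi$ is satisfiable, some monotone formula of depth $d$ and size at most $n$ has error at most $n^{-c}$ on $\mathcal D$.
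\item If $\varphi$ is unsatisfiable, every circuit in $\mathcal H_d$ of size at most $n^c$ has error at least $1/2-n^{-\gamma}$ on $\mathcal D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose an integer $a$ with $a/(a+1)>\gamma$. Take the pair from Theorem \ref{thm:induct} with $t=1$, $k=(c+1)(a+1)$, and $Z$ a sufficiently large fixed power of $|\varphi|$. Put $R=Z^a$, $n=RZ$ and $M=Z^k=n^{c+1}$. To sample $\mathcal D$, draw $y\sim\mu_0^R$, a uniform $j\in[R]$, and $z\sim\mu_1$. Output $(y,0)$ or $(y[j\leftarrow z],1)$, each with probability $1/2$.

For (i), take the disjunction of $R$ copies of the separating formula and merge the output gates. The depth is $d$, the size is at most $n$, and the error is at most $R/M\le n^{-c}$.

For (ii), let $f\in\mathcal H_d$ have size at most $n^c$. Merging AND gates at the output, we can write $f$ as a conjunction of at most $n^c$ functions $H_\ell\in\Sigma_{2d-2}(1,M)$. Except with probability $n^cM^{-3}\le1/n$, the string $y$ satisfies the conclusion of Lemma \ref{lem:plant} for all of them. If $f(y)=0$, some $H_\ell$ rejects $y$, and $f$ can accept $y[j\leftarrow z]$ only if this $H_\ell$ does. Hence
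\[
\Pr\bigl[f(y[j\leftarrow z])=1\bigr]-\Pr\bigl[f(y)=1\bigr]
\le\frac1n+K\Bigl(\frac{(\log M)^{2d}}{R}+\frac1M\Bigr)\le n^{-\gamma},
\]
because $R=n^{a/(a+1)}$ and $n$ is large. The error of $f$ is therefore at least $(1-n^{-\gamma})/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:learn}]
Suppose that a learner as in the theorem runs in time $n^{c-1}$ for large $n$, where $c\ge3$ is an integer. Choose $\gamma'\in(\gamma,1)$. Given $\varphi$, apply Theorem \ref{thm:general} with $d,c,\gamma'$, and run the learner for $n^{c-1}$ steps on examples from $\mathcal D$. Accept if it outputs a circuit in $\mathcal H_d$ of size at most $n^c$ whose empirical error on $n^3$ fresh examples is at most $1/2-n^{-\gamma}/2$. By Hoeffding's inequality, the empirical error is within $n^{-\gamma}/4$ of the true error with probability $1-o(1)$.

If $\varphi$ is satisfiable, then with probability at least $1-1/n$ all examples seen by the learner are labelled by the formula from Theorem \ref{thm:general}(i). So with probability at least $2/3-1/n$, the hypothesis has error at most $1/2-n^{-\gamma}+n^{-c}$ on $\mathcal D$. We accept with probability at least $2/3-o(1)$.

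If $\varphi$ is unsatisfiable, every permitted hypothesis has error at least $1/2-n^{-\gamma'}$, and we accept with probability $o(1)$. Thus $\NP\subseteq\mathrm{BPP}$, which implies $\NP=\RP$ \cite{Ko}.

The last sentence of the theorem follows because $\mathcal H_d$ contains all circuits of depth $d$, and $\NP=\RP$ gives a proper learner by Occam's razor \cite{BEHW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
We may assume that $c$ is an integer. Choose $\gamma'\in(\gamma,1)$, apply Theorem \ref{thm:general} with $d,2c+4,\gamma'$, and output $n^{2c+3}$ independent examples from $\mathcal D$.

If $\varphi$ is satisfiable, case (i) holds with probability at least $1-1/n$. Suppose that it is not. There are $2^{O(n^{2c})}$ circuits of size at most $n^c$. For each of them, the empirical error is more than $1/n$ below the true error with probability at most $\exp(-2n^{2c+1})$. Since $n^{-\gamma'}+1/n\le n^{-\gamma}$ for large $n$, case (ii) holds with probability $1-o(1)$.
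\end{proof}

\section{Conclusion}

For every fixed depth $d\ge2$, proper learning of Boolean circuits is NP-hard, and it remains so with an arbitrary polynomial increase in size and an increase in depth to $2d-2$. The factor $2$ comes from Theorem \ref{thm:switch}, which removes two layers of the hypothesis for each layer added to the target. Our proof does not cover membership queries or hypotheses of superpolynomial size. The main question left open is whether, for some fixed $d$, it is NP-hard to learn depth-$d$ circuits by circuits of any constant depth.

\end{document}
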